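\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\Circle}{\mathbb{S}^{1}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\lst}{\lambda_{\mathrm{st}}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\fish}{\mathfrak{f}}
\DeclareMathOperator{\var}{var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Bourgeois' contact manifolds can be overtwisted}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed overtwisted contact manifold $M$ of dimension at least five has a supporting open book whose Bourgeois contact structure on $M\times\torus^{2}$ is overtwisted. Hence the tightness theorem stated by Avdek and Zhou fails in every odd dimension $\geq 7$. The proof exhibits a loose Legendrian unknot. We also prove universal tightness when the monodromy is a product of Dehn twists of arbitrary signs.
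\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Building on work of Lutz \cite{Lutz}, Bourgeois \cite{Bou} turned each supporting open book of a closed contact manifold $(M,\xi)$ into a $\torus^{2}$-invariant contact structure on $M\times\torus^{2}$. We write $\BO(V,\phi)$ for the result when the page is a Liouville domain $V$ and the monodromy is $\phi$. Supporting open books always exist \cite{Gir02,BHH}, so this is a very general source of explicit contact manifolds. Overtwisted structures are classified by homotopy theory \cite{BEM}, so the first thing to ask about $\BO(V,\phi)$ is whether it is tight.

So far the evidence has favored tightness. If $M$ is weakly fillable then so is $M\times\torus^{2}$ \cite{MNW,Gironella,LMN}, and inverting the monodromy does not change the result \cite{LMN}. Lisi, Marinkovi\'c and Niederkr\"uger asked whether a Bourgeois structure can be overtwisted, and whether one can fail to be weakly fillable \cite[Question 1.2]{LMN}. Bowden, Gironella and Moreno \cite{BGM} proved that those of dimension $5$ are universally tight. Avdek and Zhou \cite[Theorem 1.1]{AZ} state that tightness holds in all dimensions. We show that this last statement is false, in every dimension above five and over every overtwisted base.

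\begin{theorem}\label{thm:main}
Every closed overtwisted contact manifold $(M,\xi)$ of dimension at least $5$ has a supporting open book whose Bourgeois contact structure is overtwisted.
\end{theorem}

Overtwisted manifolds have vanishing contact homology \cite{BvK,CMP} and no weak fillings (see \cite{Nie,MNW} and \cite[\S 1]{LMN}). So both parts of \cite[Question 1.2]{LMN} have a positive answer. Together with \cite{BGM} we obtain the exact range of dimensions.

\begin{cor}
For odd $d\geq 5$, all Bourgeois contact manifolds of dimension $d$ are tight if and only if $d=5$. For each odd $d\geq7$, some have vanishing contact homology and no weak filling.
\end{cor}

Our second result restores tightness, in a stronger form, for a large class of monodromies. For twists all of one sign, tightness follows from \cite{LMN}.

\begin{theorem}\label{thm:dehn}
If $\phi$ is a product of Dehn twists and inverse Dehn twists along Lagrangian spheres in $V$, then $\BO(V,\phi)$ is universally tight.
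\end{theorem}

In particular, tightness depends on the open book and not only on $(M,\xi)$. The overtwisted sphere with page $T^{*}\mathbb{S}^{n}$, $n\geq2$, and monodromy a negative Dehn twist has open books of both kinds. We do not characterize the monodromies for which $\BO(V,\phi)$ is tight. As in \cite{AZ,LMN}, pages are Liouville, and we do not claim that those in Theorem \ref{thm:main} are Weinstein.

\subsection{Outline}

The proof of Theorem \ref{thm:main} rests on the criterion of Casals, Murphy and Presas \cite{CMP}: a contact manifold is overtwisted if its Legendrian unknot is loose. It involves no counts of holomorphic curves.

In \S\ref{Sec:Bourgeois} we describe Bourgeois structures as invariant contact structures. In \S\ref{Sec:Tubes} we introduce \emph{pinched tubes}. These are copies of $\disk^{3}\times\Circle$ in a contact $7$-manifold, foliated by Legendrian disks, with one boundary circle collapsed to a point. They are relatives of the plastikstufe \cite{Nie}, the bLob \cite{MNW} and the overtwisted orange \cite{HH}. We show that their neighborhoods are overtwisted by sweeping out a loose unknot with a family of Legendrian knots. Del Pino and Nakamura \cite{dPN} use the same method for other subsets.

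In \S\ref{Sec:Example} we find a pinched tube in a Bourgeois $7$-manifold. The page is modeled on an almost toric manifold with three nodes \cite{Sym}, and the monodromy on the Lagrangian translations of Hacking and Keating \cite{HK}. We build both by hand. A reader who only wants a counterexample to \cite{AZ} can stop at Proposition \ref{prop:seven}.

In \S\ref{Sec:Induction} we raise the dimension, enlarging neighborhoods by branched covers as in \cite{NP,Gironella}. In \S\ref{Sec:Proof} we finish the proof and indicate where the argument of \cite{AZ} breaks down. Theorem \ref{thm:dehn} is proved in \S\ref{Sec:Dehn}.

\section{Bourgeois contact manifolds}\label{Sec:Bourgeois}

Throughout, $\Circle=\R/2\pi\Z$, $\torus^{2}=\Circle\times\Circle$, and $\lst=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ on $\C^{m}$. We identify $\C$ with $\R^{2}$ and put $e=(\cos\theta,\sin\theta)$ and $e'=(-\sin\theta,\cos\theta)$.

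\subsection{Detecting overtwistedness}\label{Sec:Loose}

Fix a compact ball $C$ in the standard $(\R^{3},\alpha_{\mathrm{st}})$ and a properly embedded Legendrian arc $c\subset C$ whose front is a zigzag. There is a constant $R_0$ with the following property \cite{Mur}. A connected Legendrian $\Lambda$ in a contact $7$-manifold is loose if there is a contact embedding of
\[
\bigl(C\times\{(y,\eta)\in T^{*}\R^{2}:|y|,|\eta|\leq R_0\},\ \alpha_{\mathrm{st}}-\eta\cdot dy\bigr)
\]
under which the preimage of $\Lambda$ is $c\times\{\eta=0\}$.

\begin{theorem}[{\cite[Theorem 1.1, Remark 1.2 and \S3]{CMP}}]\label{thm:CMP}
Let $(N,\ker\alpha)$ be a contact manifold of dimension at least $5$, not necessarily closed.
\begin{enumerate}
\item If the standard Legendrian unknot in $N$ is loose, then $N$ is overtwisted.
\item If $N$ is overtwisted, then so is $(N\times\disk_{R},\alpha+\lst)$ for all large $R$.
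\end{enumerate}
\end{theorem}

\subsection{Invariant contact forms}

Let $M$ be closed of dimension $2n+1\geq3$. An invariant $1$-form on $M\times\torus^{2}_{q}$ can be written $\alpha_\Phi=\alpha+\Phi\cdot dq$, with $\alpha\in\Omega^{1}(M)$ and $\Phi=\Phi_1+i\Phi_2:M\to\C$. Put
\[
\nu=\Phi_1d\Phi_2-\Phi_2d\Phi_1,\quad
\Theta=n\,\alpha\wedge d\alpha^{n-1}\wedge d\Phi_1\wedge d\Phi_2,\quad
\Omega=\Theta+\nu\wedge d\alpha^{n}.
\]
Then $\alpha_\Phi\wedge d\alpha_\Phi^{n+1}=-(n+1)\Omega\wedge dq_1\wedge dq_2$.

When $\alpha$ is contact, define $[\Phi]$ by $\Omega=[\Phi]\,\alpha\wedge d\alpha^{n}$. On the symplectization $(\R_{>0}\times M,d(t\alpha))$ we have
\[
t[\Phi]=\{t\Phi_1,t\Phi_2\},
\]
with the convention that $\{p,x\}=1$ for $dp\wedge dx$. We call $(\alpha,\Phi)$ a \emph{positive pair} if $\alpha$ is contact and $[\Phi]>0$. This is a $C^{1}$-open condition.

By \cite[\S2]{LMN}, positive pairs are exactly the representations of supporting open books. The binding is $Y=\Phi^{-1}(0)$, the fibration is $\arg\Phi$, and the Liouville form on the pages is $\alpha/|\Phi|$. The Bourgeois structure is $\ker\alpha_\Phi$, up to the sign convention $q_2\mapsto-q_2$. The next lemma uses a computation from \cite[\S3]{LMN}.

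\begin{lemma}\label{lem:invariant}
Suppose that $\alpha_\Phi$ is contact. After multiplying $(\alpha,\Phi)$ by a positive function, $(\alpha+K\nu,\Phi)$ and $(\alpha-K\nu,\overline{\Phi})$ are positive pairs for all large $K$, and they induce opposite orientations on $M$. Moreover, $\ker\alpha_\Phi$ is equivariantly contactomorphic to the Bourgeois structure of the first pair.
\end{lemma}

\begin{proof}
Orient $M$ by $\Omega$. Along $Y$ we have $\Theta=\Omega$, so $\Theta>0$ on some $\{|\Phi|\leq\epsilon\}$. Let $\rho(r)$ be nondecreasing, equal to $r$ near $0$ and constant for $r\geq\epsilon$. Multiply the pair by $f=\rho(r)/r$, where $r=|\Phi|$. This multiplies $\Theta$ by $f^{n}\rho\rho'/r$, so now $\Theta\geq0$ everywhere. For $\alpha_K=\alpha+K\nu$ we have
\[
\alpha_K\wedge d\alpha_K^{n}=\alpha\wedge d\alpha^{n}+K(\Omega+\Theta),
\]
which has the sign of $K$ when $|K|$ is large. The map $q\mapsto q+K(\Phi_2,-\Phi_1)$ pulls $\alpha_\Phi$ back to $(\alpha_K)_\Phi$, so $\Omega$ does not depend on $K$. Conjugating $\Phi$ changes its sign.
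\end{proof}

\subsection{Bundles of pages}\label{Sec:Pages}

Let $\mathcal V\to\Circle_\theta$ be a bundle of complete Liouville manifolds whose cylindrical end is trivialized as $[1,\infty)_t\times Y\times\Circle$. Let $\sigma$ be a $1$-form on $\mathcal V$ which restricts to the Liouville forms on the fibers and equals $t\alpha_Y$ on the end. Then
\begin{equation}\label{eq:paper}
\sigma+e\cdot dq
\end{equation}
is a contact form on $\mathcal V\times\torus^{2}$. On the end it is $t(\alpha_Y+\Phi\cdot dq)$ with $\Phi=e/t$. So the contact structure extends over $M\times\torus^{2}$, where $M=\mathcal V\cup(Y\times\{\Phi=0\})$. By Lemma \ref{lem:invariant} it is the Bourgeois structure of this open book. Every Bourgeois structure has this form, by the normal form near the binding \cite{Gir20,LMN}.

\begin{rmk}\label{rmk:handles}
Let $S\subset Y$ be a framed isotropic sphere. Attach a Weinstein handle to the page along $S$ and extend the monodromy by the identity. This performs surgery along $S$ on both $Y$ and $M$. The handle can be attached at an arbitrarily large level $t$. So by \eqref{eq:paper}, the Bourgeois manifold changes only in an arbitrarily small neighborhood of $S\times\torus^{2}$. A $1$-handle joining the pages of two open books gives an open book for the contact connected sum.
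\end{rmk}

\section{Pinched tubes are overtwisted}\label{Sec:Tubes}

\subsection{Definition and uniqueness}

Give $\R_z\times\C^{3}_{u,v,a}$ the contact form $dz+\lst$. Where $u\neq0$, put
\begin{equation}\label{eq:toric}
\mu=\tfrac12(|u|^{2}-|v|^{2}),\quad \vartheta=\arg u,\quad g=ve^{i\vartheta},
\end{equation}
so that $\lst(u,v)=\mu\,d\vartheta+\lst(g)$. Consider the cone
\[
\mathcal C=\{0\}\cup\{z=0,\ u\neq0,\ \mu\geq0,\ a=-\bar g\}.
\]
On $\mathcal C\setminus0$ the functions $(\mu,g,\vartheta)$ are coordinates, and the contact form restricts to $\mu\,d\vartheta$.

\begin{defn}
A \emph{pinched tube} in a contact $7$-manifold is a compact subset $B$ with a point $o\in B$ such that the following hold.
\begin{enumerate}
\item In a Darboux chart centered at $o$, $B$ coincides with $\mathcal C$.
\item $B\setminus o$ is a smooth submanifold with boundary, identified with $(D\setminus *)\times\Circle_\vartheta$, where $D$ is a closed $3$-ball and $*\in\partial D$. A contact form restricts on it to $m\,d\vartheta$, where $m$ is positive in the interior and vanishes transversely on the boundary.
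\item Near $o$, the angle $\vartheta$ is that of \eqref{eq:toric}, and $(\mu,g)$ are smooth coordinates on $D$ centered at $*$.
\end{enumerate}
\end{defn}

The goal of this section is the following.

\begin{prop}\label{prop:tube}
Every neighborhood of a pinched tube is overtwisted.
\end{prop}

\begin{lemma}\label{lem:unique}
Any two pinched tubes $B_0,B_1$ have contactomorphic neighborhoods, by a map taking $B_0$ to $B_1$.
\end{lemma}

\begin{proof}
Let $F$ be the contactomorphism near the pinch points given by the two charts. It induces a germ of diffeomorphism $(D_0,*)\to(D_1,*)$, which extends to a diffeomorphism of balls. Taking the product with $\Circle$ gives a map $f:B_0\to B_1$ equal to $F$ near $o$. It matches the restricted contact forms up to a smooth positive factor. After rescaling one form, we may assume that $f$ matches them exactly and that $F$ is strict.

In the $8$-dimensional symplectization, the symplectic form restricts to the $5$-manifold $\R_{>0}\times(B_i\setminus o)$ as $d(tm)\wedge d\vartheta$. This has constant rank $2$, so the submanifold is coisotropic. We now run the proof of the coisotropic neighborhood theorem \cite{Got}, equivariantly for $\R_{>0}$ and relative to $F$.

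At each point, the symplectic isomorphisms extending the derivative of $\mathrm{id}\times f$ form a nonempty contractible space. So there is an equivariant diffeomorphism of neighborhoods which extends $f$ and $F$ and whose derivative along the submanifold is symplectic. The two homogeneous Liouville forms then agree at points of the submanifold and near $o$. Moser's vector field is equivariant and vanishes there, and its flow gives the required contactomorphism.
\end{proof}

\subsection{A model}

Let $(r,\vartheta)$ be action-angle coordinates on a disk, with $r=0$ at the center. Put
\[
O=\R_z\times\{r<3\pi/2\},\qquad \alpha_O=\cos r\,dz+\sin r\,d\vartheta.
\]
Give $P=O\times\C^{2}_\zeta$ the form $\alpha_O+\lst$, and let
\[
B=\{z=0,\ \zeta\in e^{-i\vartheta/2}\R^{2},\ |\zeta|^{2}\leq4\sin r\}.
\]

This is a pinched tube. Indeed, use the unitary coordinates $v=(\zeta_1+i\zeta_2)/\sqrt2$ and $a=(-\zeta_1+i\zeta_2)/\sqrt2$, and put $g=ve^{i\vartheta}$. Then
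\[
B=\{z=0,\ a=-\bar g,\ |g|^{2}\leq2\sin r\},
\]
and the contact form restricts to $(\sin r-|g|^{2}/2)\,d\vartheta$. For the Darboux chart, divide the form by $\cos r$, divide $(v,a)$ by $\sqrt{\cos r}$, and set $u=\sqrt{2\tan r}\,e^{i\vartheta}$.

Let $\mathcal T=\{\zeta\in e^{-i\vartheta/2}\R^{2},\ |\zeta|\leq2\}\subset\Circle\times\C^{2}$ be the slice of $B$ at $r=\pi/2$. For an open set $U\supset\mathcal T$, put
\[
P_U=P\setminus\{r=\pi/2,\ (\vartheta,\zeta)\notin U\}.
\]

\begin{lemma}\label{lem:squeeze}
For each neighborhood $\mathcal N$ of $B$ there is an open set $U\supset\mathcal T$ such that every compact subset of $P_U$ can be moved into $\mathcal N$ by a contactomorphism of $P$.
\end{lemma}

\begin{proof}
Where $\cos r\neq0$, consider the flow which fixes $\vartheta$, multiplies $z$ and $\tan r$ by $e^{-s}$, and multiplies $\zeta/\sqrt{|\cos r|}$ by $e^{-s/2}$. It scales $(\alpha_O+\lst)/|\cos r|$ by $e^{-s}$. On $\{0<r<\pi\}$ it multiplies $\cot r$ by $e^{s}$ and fixes $(\vartheta,\zeta/\sqrt{\sin r})$. So it extends to a contact flow on $P$.

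Put $Q_U=\{0<r<\pi,\ (\vartheta,\zeta/\sqrt{\sin r})\in U\}$. The closure of $Q_{\mathcal T}\cap\{z=0\}$ is $B$. Choose $U$ bounded and so close to $\mathcal T$ that the closure of $Q_U\cap\{z=0\}$ lies in $\mathcal N$. A compact subset of $P_U$ is the union of a compact subset of $Q_U$ and a compact subset of $\{\cos r\neq0\}$. As $s\to\infty$, the first stays in $Q_U$ while $z\to0$. The second converges uniformly to $\{z=0,\ \zeta=0,\ r\in\{0,\pi\}\}\subset B$.
\end{proof}

By Lemmas \ref{lem:unique} and \ref{lem:squeeze}, it suffices to find a loose standard unknot in $P_U$ for every $U$.

Write $\zeta=y+i\eta$. Flowing for time $y\cdot\eta/2$ along the Reeb field $\cos r\,\partial_z+\sin r\,\partial_\vartheta$ of $\alpha_O$ identifies $P$ with
\[
(O\times T^{*}\R^{2},\ \alpha_O-\eta\cdot dy).
\]
This preserves $r$. At $r=\pi/2$ it only replaces $\vartheta$ by $\vartheta+y\cdot\eta/2$. We use these coordinates from now on, and keep the names $\mathcal T$ and $U$.

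\subsection{Profiles}

A \emph{profile} is a function $h(y)=\int_{|y|}^{2}k(s)\,ds$ on $\{|y|\leq2\}\subset\R^{2}$. Here $k\geq0$ is smooth on $[0,2)$, vanishes near $0$, and is a positive multiple of $\sqrt{4-s^{2}}$ near $2$. Then $h^{2/3}$ is smooth, with nonzero derivative along $|y|=2$. Put
\[
J(h)=\{(\vartheta,y,\eta)=(h(y),y,\nabla h(y))\}\cup\{(-h(y),y,-\nabla h(y))\}.
\]

\begin{lemma}\label{lem:profiles}
There are $\rho>0$ and a smooth family of profiles $h_t$, $0<t\leq1$, with the following properties.
\begin{enumerate}
\item $U$ contains every $J(h_t)$, and also $\Circle\times\{|y|,|\eta|\leq\rho\}$.
\item Each $h_t$ is constant on $\{|y|\leq\rho\}$.
\item For small $t$, $h_t$ is $t$ times a fixed profile, and $h_1(0)=\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\kappa\geq0$, first take $k(s)=\min(\kappa s,\sqrt{4-s^{2}})$. The resulting $h$ has $h(0)=\tau$, where $\tau=2\arctan\kappa$. We claim that $J(h)\subset\mathcal T$.

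In the old coordinates, consider the disk $\{\vartheta=\tau\}$ of $\mathcal T$. On it $\eta=-\kappa y$, and the new angle is $\tau-\kappa|y|^{2}/2$. Next consider the boundary points of $\mathcal T$ with $0\leq\vartheta\leq\tau$. There $|y|=2\cos(\vartheta/2)$ and $\eta=-\sqrt{4-|y|^{2}}\,y/|y|$. The new angle is $\vartheta-\sin\vartheta=\int_{|y|}^{2}\sqrt{4-s^{2}}\,ds$. These two pieces form one half of $J(h)$, and the other half follows by symmetry.

Now replace $k$ by
\[
(1+\epsilon)\min\bigl(\kappa\max(s-\epsilon,0),\ \sqrt{4-s^{2}}\bigr).
\]
Before the factor $1+\epsilon$ is applied, each point of the new graph lies within horizontal distance $\epsilon$ of the old graph, and the area under the graph drops by at most $2\epsilon$. So the new $J(h)$ lies within $O(\epsilon)$ of $\mathcal T$, uniformly in $\kappa$. Fix $\epsilon$ small enough that all these sets lie in $U$. We have
\[
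h(0)\geq(1+\epsilon)(2\arctan\kappa-2\epsilon),
\]
and this exceeds $\pi$ for some $\kappa=\kappa_1$.

Take $\kappa_0>0$ small. For $\kappa\in[\kappa_0,\kappa_1]$, round the two corners of $k$ by a $C^{0}$-small change. Precede this family by the multiples of its first member. Their sets $J$ are close to the disk $\{\vartheta=0,\ \eta=0,\ |y|\leq2\}\subset\mathcal T$. Stop when $h(0)$ first equals $\pi$. Any sufficiently small $\rho<\epsilon/2$ works, since $\Circle\times\{0\}\subset\mathcal T$.
\end{proof}

\subsection{A family of Legendrian knots}

On $\{r>0\}\subset O$ put
\begin{equation}\label{eq:jet}
w=z\cos r+\vartheta\sin r,\qquad p=-z\sin r+\vartheta\cos r,
\end{equation}
so that $\alpha_O=dw-p\,dr$. We draw fronts in the $(r,w)$-plane. We use these coordinates centered at $\vartheta=0$. We also use them centered at $\vartheta=\pi$, with $\vartheta-\pi$ in place of $\vartheta$.

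Fix a function $\chi(r)\geq0$ whose zero set is a small closed interval about $\pi/2$, with $(r-\pi/2)\chi'>0$ elsewhere. For small $\tau>0$, let $\ell_\tau\subset O$ be the Legendrian knot with front
\begin{equation}\label{eq:small}
w=\pm\sin r\,\bigl(\tau^{2/3}-\chi(r)\bigr)^{3/2},
\end{equation}
centered at $\vartheta=0$.

Next let $\fish\subset J^{1}(0,5\pi/4)$ be the Legendrian arc with front $w=\pm b(r)$, $r\geq\pi/8$. Here $b=(r-\pi/8)^{3/2}$ near $\pi/8$, $b'>0$ on $(\pi/8,\pi/4]$, and $b=\sin r$ for $r\geq\pi/4$. This front has one cusp followed by one crossing, at $r=\pi$.

Such an arc is stabilized. Add a swallowtail to one branch by a Reidemeister I move. A Reidemeister II move then removes both crossings and leaves a cusp with a zigzag next to it. Hence there is a contact embedding
\begin{equation}\label{eq:j}
j:C\to J^{1}(0,5\pi/4)\qquad\text{with}\qquad j^{-1}(\fish)=c.
\end{equation}
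Let $d_\delta$ be the dilation $(r,p,w)\mapsto(r,\delta p,\delta w)$, viewed as a map into $O$ by the coordinates centered at $\vartheta=\pi$.

\begin{lemma}\label{lem:knots}
There is $\tau_0>0$ such that, for every small $\delta>0$, the knots $\ell_\tau$, $\tau\leq\tau_0$, extend to a smooth family of Legendrian knots $\ell_\tau\subset O$, $0<\tau\leq\pi-\delta$, with the following properties.
\begin{enumerate}
\item Near $\{r=\pi/2\}$, $\ell_\tau$ consists of the two arcs $\{z=0,\ \vartheta=\pm\tau\}$.
\item $\ell_{\pi-\delta}\cap\{0<r<5\pi/4,\ |\vartheta-\pi|<\pi/2\}=d_\delta(\fish)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Forgetting $z$ projects $\{r<\pi/2\}$ to a plane $R_+$ and $\{r>\pi/2\}$ to a cylinder $R_-$. Call a properly embedded line in $R_\pm$ a \emph{cap of angle $\tau$} if it consists of the rays $\vartheta=\pm\tau$ near $r=\pi/2$ and has $\int\tan r\,d\vartheta=0$. A cap lifts to an embedded Legendrian arc with $z=0$ on both rays. So two caps, one on each side, give a knot satisfying (1).

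The knots \eqref{eq:small} are of this kind. Indeed, with $H=(\tau^{2/3}-\chi)^{3/2}$, along them we have $\vartheta=\pm(H+H'\sin r\cos r)$. This is small, and it is nonzero away from the cusps because $H'\cos r\geq0$.

Now take $\tau=\pi-\delta$. In $R_+$ use the projection of $d_\delta(\fish)$. It is embedded, since on it $\vartheta-\pi=\pm\delta(b\sin r+b'\cos r)$. In $R_-$ follow the two rays as far as $r=5\pi/4$. Join them by an arc in $\{|\vartheta|\leq\pi-\delta\}$ which enters $\{r<5\pi/4\}$ only where $|\vartheta|<\pi/2$. Since $\tan r\to-\infty$ as $r\searrow\pi/2$, we can make the integral vanish by pushing a finger of this arc towards $r=\pi/2$. Then (2) holds.

It remains to join these caps to those of angle $\tau_0$. Ignoring the integral condition, this can be done through embedded lines, because everything takes place in the plane $R_+$ or in the strip $\{|\vartheta|<\pi\}\subset R_-$. All the lines in this compact family are standard on a common neighborhood of $r=\pi/2$. That neighborhood has infinite area for $d(\tan r\,d\vartheta)$. We restore the integral condition by displacing one ray there through a very small angle along a long compact interval, with amplitude proportional to the defect.
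\end{proof}

\subsection{The loose unknot}

\begin{proof}[Proof of Proposition \ref{prop:tube}]
Fix $U$, and take $\rho$ and $h_t$ from Lemma \ref{lem:profiles}. Write $j^{*}(dw-p\,dr)=f\alpha_{\mathrm{st}}$, with $j$ as in \eqref{eq:j}. Choose $\delta$ so small that Lemma \ref{lem:knots} applies, that $d_\delta\circ j$ embeds $C$ in $\{|\vartheta-\pi|<\pi/2\}$, and that
\[
\delta R_0^{2}\max|f|\leq\rho^{2}.
\]
Let $t_1$ be the first time at which $h_t(0)=\pi-\delta$.

For $t\leq t_1$, let $\Lambda_t$ be the closure of
\[
\bigl\{(m,y,\eta):\ |y|<2,\ m\in\ell_{h_t(y)},\ \eta=\alpha_O(\partial_\tau\ell_\tau)(m)\,\nabla h_t(y)\bigr\}.
\]
Over $|y|<2$ this is the suspension of a Legendrian isotopy, so it is an embedded Legendrian. Where $h_t\leq\tau_0$, it is the Legendrian with front
\begin{equation}\label{eq:saucer}
w=\pm\sin r\,\bigl(h_t(y)^{2/3}-\chi(r)\bigr)^{3/2}
\end{equation}
over the $(r,y)$-space. Zero is a regular value of $h_t^{2/3}-\chi$, so the closure is smooth along $|y|=2$. Thus $\Lambda_t$ is an isotopy of closed Legendrians. By Lemma \ref{lem:knots}(1),
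\[
\Lambda_t\cap\{r=\pi/2\}=\{z=0\}\times J(h_t).
\]
So the isotopy takes place in $P_U$.

For small $t$, \eqref{eq:saucer} describes all of $\Lambda_t$. It is then a thin flying saucer over a $3$-ball in $(0,\pi)\times\{|y|\leq2\}$, and the zero section over this set lies in $P_U$. Shrink the ball to a small round one, scaling the fronts in $w$ so that they stay near the zero section. This shows that $\Lambda_t$ is the standard unknot in $P_U$. Hence so is $\Lambda_{t_1}$.

Over $\{|y|\leq\rho\}$, the Legendrian $\Lambda_{t_1}$ is exactly $\ell_{\pi-\delta}\times\{\eta=0\}$. Consider the embedding of $C\times\{|y|,|\eta|\leq R_0\}$ given by
\[
(m,y,\eta)\mapsto\Bigl(d_\delta j(m),\ \frac{\rho}{R_0}\,y,\ \frac{\delta f(m)R_0}{\rho}\,\eta\Bigr).
\]
It pulls $\alpha_O-\eta\cdot dy$ back to $\delta f\cdot(\alpha_{\mathrm{st}}-\eta\cdot dy)$. Its image lies in $\{|y|,|\eta|\leq\rho\}$, hence in $P_U$. By Lemma \ref{lem:knots}(2), the preimage of $\Lambda_{t_1}$ is $c\times\{\eta=0\}$. So $\Lambda_{t_1}$ is loose.

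The isotopy and the loose chart fill a compact subset of $P_U$. Lemmas \ref{lem:unique} and \ref{lem:squeeze} move them into any given neighborhood of any pinched tube, and Theorem \ref{thm:CMP}(1) applies.
\end{proof}

\section{A pinched tube in a Bourgeois $7$-manifold}\label{Sec:Example}

\subsection{Inserting a node}\label{Sec:Node}

Start with $T^{*}\torus^{2}$, with coordinates $(p,x)$ and Liouville form $p\cdot dx$. Fix a \emph{phase} $\gamma\in\Circle$. Near the point $(p_2,x_2)=(1,\gamma)$ of the cylinder $\R_{p_2}\times\Circle_{x_2}$, put
\[
g=g_1+ig_2=(p_2-1)+i(x_2-\gamma).
\]
On the complement of this point choose a circle-valued function $\beta$ of $(p_2,x_2-\gamma)$ with
\[
\beta=0\ \text{ for }p_2\leq\tfrac12,\qquad \beta=\arg g\ \text{ near }g=0,\qquad \beta=x_2-\gamma\ \text{ for }p_2\geq\tfrac32.
\]
This is possible because the degrees on the three boundary circles are compatible.

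Let $G$ be the time-one flow of the Hamiltonian $-p_1\beta$. It is well defined, because the flow of $2\pi p_1$ has period one. It is a symplectomorphism between neighborhoods of $\{p_1=0,\ g\neq0\}$ and preserves $p_1$. It is the identity for $p_2\leq\frac12$, and
\begin{align}
G(p,x)&=(p_1,\ p_2+p_1,\ x_1-x_2+\gamma,\ x_2)&&\text{for }p_2>\tfrac32,\label{eq:outer}\\
G(p_1,x_1,g)&=\bigl(p_1,\ x_1-\arg g,\ g\sqrt{1+2p_1/|g|^{2}}\bigr)&&\text{near }g=0.\label{eq:inner}
\end{align}

Remove the circle $\{p_1=0,\ g=0\}$ from the half-spaces $\{p_1\geq0\}$ and $\{p_1\leq0\}$. Glue the first to the second along collars, using $G$. Now $\C^{2}_{u,v}\setminus0$ has the two symplectic charts
\begin{equation}\label{eq:charts}
(p_1,x_1,g)=\Bigl(\mu,\ \arg u,\ \frac{uv}{|u|}\Bigr),\qquad
(p_1,x_1,g)=\Bigl(\mu,\ -\arg v,\ \frac{uv}{|v|}\Bigr),
\end{equation}
with $\mu$ as in \eqref{eq:toric}. Their transition map is \eqref{eq:inner}. So the missing circle can be filled in by one point, the origin of $\C^{2}$, which we call the \emph{node}. The result is a symplectic manifold which differs from $T^{*}\torus^{2}$ only along the ray $\{p_1=0,\ p_2\geq\frac12\}$.

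We also need a primitive. We have $G^{*}(p\cdot dx)-p\cdot dx=dk_0$, where $k_0$ is the integral of $-p_1p_2\,\partial_{p_2}\beta$ along the flow. The function $k_0$ is single-valued. It vanishes on $\{p_1=0\}$, and it vanishes identically for $p_2<\frac12$ and for $p_2>\frac32$. In both charts \eqref{eq:charts},
\[
p\cdot dx=\lst+d\psi(g),\qquad \psi(g)=g_2+\tfrac12g_1g_2.
\]
It follows that $k_0=\psi\circ G-\psi$ near the node, as both sides have the same differential and vanish on $\{p_1=0\}$.

By a partition of unity, there are functions $k_\pm$ on the two sides with $k_+-k_-\circ G=k_0$. We take them equal to $-\psi$ near the node and supported near $\{p_1=0,\ \frac12\leq p_2\leq\frac32\}$. The forms $p\cdot dx+dk_\pm$ then glue to a Liouville form which equals $\lst$ near the node. We make all choices for $\gamma=0$ and translate them in $x_2$, so they depend smoothly on $\gamma$.

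\subsection{The open book}

Let
\[
\begin{array}{lll}
m_1=(0,1),& m_2=(-1,1),& m_3=(-1,0),\\
n_1=(1,0),& n_2=(1,1),& n_3=(0,1).
\end{array}
\]
For each $i$ there is an element of $SL_2(\Z)$, acting on $T^{*}\torus^{2}$, which turns $p_1$ into $\langle p,n_i\rangle$ and $x_2$ into $\langle x,m_i\rangle$. Use it to insert a node along the ray $\R_{>0}m_i$, with phase $\gamma_i$. For $i=1$ we use the identity. The three modifications are disjoint, and the last two are supported in $\{p_1<0\}$.

Let $V_\theta$ be the Liouville manifold obtained with the phases
\[
(\gamma_1,\gamma_2,\gamma_3)=(\theta,-2\theta,\theta),\qquad\theta\in\Circle.
\]
These manifolds form a smooth bundle $\mathcal V\to\Circle$.

The rays divide the $p$-plane into sectors $S_0,S_1,S_2$, where crossing the $i$th ray counterclockwise leads from $S_{i-1}$ to $S_i$ and $S_3=S_0$. The sector $S_0$ contains the half-plane $\{p_1\geq0\}$. Outside a compact set, the Liouville form is $p\cdot dx$ on each sector. By \eqref{eq:outer}, the gluing from $S_{i-1}$ to $S_i$ is there given by
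\[
(p,x)\mapsto\bigl(p+\langle p,n_i\rangle m_i,\ x-(\langle x,m_i\rangle-\gamma_i)n_i\bigr).
\]
So $V_\theta$ is complete, with a cylindrical end over a torus bundle $Y$.

Put $w_0=w_3=(0,0)$, $w_1=(1,0)$ and $w_2=(0,-1)$. One checks for $i=1,2,3$ that
\[
\theta w_i=\theta w_{i-1}-\bigl(\langle\theta w_{i-1},m_i\rangle-\gamma_i\bigr)n_i.
\]
Hence the translations $x\mapsto x+\theta w_i$ on the sectors $S_i$ intertwine the gluing maps of $V_0$ with those of $V_\theta$. They preserve $p\cdot dx$ and are $2\pi$-periodic in $\theta$. So they trivialize the end of $\mathcal V$, and \emph{this trivialization is the identity over $S_0$}.

By \S\ref{Sec:Pages} we obtain an open book on a closed $5$-manifold $M$, and its Bourgeois structure on $M\times\torus^{2}$. We choose $\sigma$ to equal $\lst$ in the chart $\C^{2}\times\Circle_\theta$ about the first node.

\begin{prop}\label{prop:seven}
This Bourgeois contact $7$-manifold is overtwisted. More precisely, there is a point $y_0$ of the binding such that $(M\setminus y_0)\times\torus^{2}$ is overtwisted.
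\end{prop}

\begin{proof}
Work over the half-space $\{p_1\geq0\}$, away from the node. There
\[
\sigma=p\cdot dx+dk+l\,d\theta
\]
for functions $k$ and $l$. Both vanish for large $|p|$, because the trivialization is the identity over $S_0$. Let $B\subset M\times\torus^{2}$ be the closure of
\[
\{p_1\geq0,\ x_2=0,\ q=-ke+le'\}.
\]
On this set $e\cdot dq=-dk-l\,d\theta$. So the contact form \eqref{eq:paper} restricts to $p_1\,dx_1$.

For large $|p|$ the set is $\{p_1\geq0,\ x_2=0,\ q=0\}$. Its closure is therefore smooth along the binding, where the contact form restricts to $(p_1/t)\,dx_1$. The parameters $(p,\theta)$, together with the arc at infinity, form the $3$-ball
\[
D=\{(p,p')\in\R^{4}\setminus0:\ p_1\geq0\}/\R_{>0},
\]
in which $(p,\theta)$ corresponds to $[p,e(\theta)]$. The first node has phase $\theta$, so it meets $\{x_2=0\}$ only when $\theta=0$. Hence $B$ is $D\times\Circle_{x_1}$ with exactly one circle collapsed. That circle lies over the boundary point $*$ given by $p=(0,1)$ and $\theta=0$.

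It remains to examine $B$ near the collapsed point $o$. Here $x_2=\theta+g_2$, so
\[
p\cdot dx=\lst+d\psi+(1+g_1)\,d\theta.
\]
Thus $k=-\psi$ and $l=-(1+g_1)$, and $B$ is given by
\[
\mu\geq0,\qquad\theta=-g_2,\qquad e\cdot q=\psi(g),\qquad e'\cdot q=-1-g_1.
\]
Introduce the coordinates
\[
a=a_1+ia_2=(1+e'\cdot q)-i\theta,\qquad z=e\cdot q-a_2+\tfrac12a_1a_2.
\]
Then $e\cdot dq=dz+\lst(a)$, so $(z,u,v,a)$ is a Darboux chart. In it the equations of $B$ become $\mu\geq0$, $a=-\bar g$ and $z=0$. This is the cone $\mathcal C$. Also $x_1=\arg u$, and $(\mu,g)=(p_1,\ p_2-1-i\theta)$ are coordinates on $D$ at $*$.

So $B$ is a pinched tube. Apply Proposition \ref{prop:tube}, and take $y_0$ over any direction with $p_1<0$.
\end{proof}

\subsection{The base is a sphere}

\begin{lemma}\label{lem:sphere}
$M$ is a homotopy $5$-sphere.
\end{lemma}

\begin{proof}
Let $V$ be a large compact truncation of $V_0$. Each sector retracts onto its two boundary rays. The part of $V_0$ over the $i$th ray is $\torus^{2}\times[0,\infty)$ with a circle of class $n_i$ collapsed. So $V$ is homotopy equivalent to $\torus^{2}$ with three disks attached along $n_1,n_2,n_3$. Hence $V$ and $M$ are simply connected, $H_3(V)=0$, and $H_2(V)\cong\Z^{2}$. The class $T$ of a torus fiber is primitive.

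The exact sequence of $(M,V)$ identifies $H_2(M)$ with the cokernel of the variation map $\var:H_2(V,\partial V)\to H_2(V)$ of the monodromy. By Poincar\'e duality it suffices to show that the form $b(x,y)=\var(x)\cdot y$ on $H_2(V,\partial V)$ is unimodular.

The set $E_\theta=\{p_1\geq0,\ p_2=1,\ x_2=\theta\}$, closed up by the node, is a disk in $V_\theta$. As $\theta$ goes once around, its boundary sweeps out a torus fiber of $Y$ once. So its class $E$ satisfies $\var(E)=\pm T$, and in particular $E$ is primitive. Also $T\cdot E=0$. Hence there is a basis $E,L$ with $T\cdot L=1$, and then $b(E,E)=0$ and $b(E,L)=\pm1$.

The monodromy preserves intersection numbers, so
\[
b(E,L)+b(L,E)+\var(E)\cdot\var(L)=0.
\]
The last term vanishes, as $T$ comes from $\partial V$. Thus $b(L,E)=\mp1$, and $b$ is unimodular.
\end{proof}

\section{Raising the dimension}\label{Sec:Induction}

Call a positive pair on a homotopy sphere $M$ a \emph{seed} if its binding contains a point $y_0$ such that $(M\setminus y_0)\times\torus^{2}$ is overtwisted. By \S\ref{Sec:Example} there is a seed of dimension $5$.

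\begin{prop}\label{prop:seeds}
There is a seed in every odd dimension $d\geq5$.
\end{prop}

For the rest of this section, $(\alpha,\Phi)$ is a seed on $M^{d}$ with binding $Y$. We construct a seed of dimension $d+2$. By Lemma \ref{lem:invariant} we may assume that $(\alpha-K\nu,\overline{\Phi})$ is a positive pair for some fixed $K$, inducing the opposite orientation.

\subsection{An open book on $M\times\torus^{2}$}

Choose a supporting open book of $Y$ with $y_0$ on its binding \cite{Gir02,BHH}. Represent it by a positive pair $(\alpha|_Y,\Psi_Y)$, and extend $\Psi_Y$ smoothly to $M$. For a positive integer $L$ and $0<\delta\leq1$, put
\begin{gather*}
M'=M\times\torus^{2}_x,\qquad\alpha'=\alpha+L\,\Phi\cdot dx,\qquad f(p,x)=p\cos x+i\sqrt{p^{2}+\delta^{2}}\,\sin x,\\
\Psi=f(L\Phi_1,x_1)+i\,f(L\Phi_2,x_2)+\Psi_Y.
\end{gather*}
Let $M_0=M\times\{0\}$, and let $M_1$ be the graph $x=(0,\pi)-\frac KL(\Phi_2,-\Phi_1)$.

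\begin{lemma}\label{lem:join}
If $L$ is large and $\delta$ is small in terms of $L$, then $(\alpha',\Psi)$ is a positive pair on $M'$. It restricts to positive pairs on $M_0$ and $M_1$, and $[M_0]+[M_1]=0$ for the contact orientations.
\end{lemma}

\begin{proof}
Work in the symplectization of $M'$, at $t=1$. The functions $p_j=Lt\Phi_j$ generate the translations in $x_j$. So $\{p_i,x_j\}=\delta_{ij}$, and $p_j$ commutes with every function which is independent of $x$.

In the local coordinates $Lx$, the form $\alpha'$ does not depend on $L$. Hence
\[
\{x_1,x_2\}=O(L^{-2}),\qquad\{x_j,t\Psi_Y\}=O(L^{-1}),
\]
and the bracket $[\Psi_Y]$ on $M'$ does not depend on $L$. Along $\{\Phi=0\}$, that bracket equals the one on the symplectic reduction, which is the symplectization of $Y$. So it is positive there, and $[\Psi_Y]\geq c_0-C_0|\Phi|$ for some constants $c_0,C_0>0$.

The homogeneous function $t\Psi$ is obtained by replacing $L\Phi_j$, $\delta$ and $\Psi_Y$ with $p_j$, $\delta t$ and $t\Psi_Y$. Therefore
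\[
d(t\Psi)=\sum_{j}(A_j\,dp_j+B_j\,dx_j)+d(t\Psi_Y)+O(\delta)\,dt,
\]
with $|A_j|\leq1$ and $|B_j|\leq|p_j|+\delta$. With $s_j=\sqrt{p_j^{2}+\delta^{2}}$, we compute
\[
\operatorname{Im}(\overline{A_j}B_j)=s_j\cos^{2}x_j+\frac{p_j^{2}}{s_j}\sin^{2}x_j\geq|p_j|-\delta.
\]
Now expand $[\Psi]=\frac1{2i}\{t\overline{\Psi},t\Psi\}$. The terms $\operatorname{Im}(\overline{A_j}B_j)$ contribute at least $L|\Phi|-2\delta$. The terms involving $\{x_1,x_2\}$ and $\{x_j,t\Psi_Y\}$ are $O(|\Phi|+\delta)$, uniformly in $L$. Thus
\[
[\Psi]\geq c_0+(L-C_1)|\Phi|-C_L\delta,
\]
where $c_0$ and $C_1$ are independent of $L$ and $\delta$, and $C_L$ is independent of $\delta$. This is positive when $L>C_1$ and $\delta$ is small.

On $M_0$ the pair restricts to $(\alpha,L\Phi+\Psi_Y)$. On $M_1$ the form restricts to $\alpha-K\nu$, and $\Psi/L\to\overline{\Phi}$ in $C^{1}$ as $L\to\infty$, uniformly in $\delta$. So both restrictions are positive for large $L$. The two submanifolds are isotopic and carry opposite orientations.
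\end{proof}

\subsection{A branched cover}

Let $N'=M'\times\torus^{2}_q$ carry the Bourgeois structure of $(\alpha',\Psi)$. By Lemma \ref{lem:join}, the $N_j=M_j\times\torus^{2}$ are invariant contact submanifolds of codimension $2$, with $[N_0]+[N_1]=0$.

The form on $N_0$ is the pullback of $\alpha+(\Phi+\Psi_Y/L)\cdot dq$ under the covering $q\mapsto Lq$. For large $L$, the latter form is $C^{\infty}$-close to $\alpha_\Phi$. By Gray stability, $N_0$ contains an overtwisted disk whose projection to $M$ misses $y_0$.

On $Y\times\torus^{2}_x$ we have $\Psi=\Psi_Y+i\delta\sin x_1-\delta\sin x_2$, and $\Psi_Y|_Y$ is a submersion at $y_0$. So for small $\delta$ the binding $\{\Psi=0\}$ contains a torus
\[
T=\{(y(x),x)\},\qquad y(x)\in Y\text{ near }y_0,\quad y(0)=y_0.
\]
It meets $M_0$ only at $(y_0,0)$, and it meets $M_1$ once.

The normal bundles of the $N_j$ are equivariantly trivial. The equivariant neighborhood theorem gives disjoint neighborhoods $N_j\times\disk_\epsilon$, and an invariant contact form on $N'$ which equals $\alpha_j+\frac12R^{2}d\varphi$ on them. Here $(R,\varphi)$ are polar coordinates and $\alpha_j$ is a contact form on $N_j$. We take $\epsilon$ so small that the product of a neighborhood of the overtwisted disk with $\disk_\epsilon$ projects to a subset of $M'$ whose closure misses $T$.

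Let $\Sigma\to\torus^{2}$ be a $k$-fold cyclic cover, totally ramified over $0$ and $(0,\pi)$. Isotope $M_1$ to $M\times\{(0,\pi)\}$ and pull this cover back. We obtain a cover $\widetilde M\to M'$ branched along $M_0\cup M_1$, with $\widetilde M$ homeomorphic to $M\times\Sigma$. Give it the smooth structure in which the covering map is $(R,\varphi)\mapsto(R,k\varphi)$ near the branch locus.

The contact form lifts to an invariant contact form on $\widetilde N=\widetilde M\times\torus^{2}$, equal to $\alpha_j+\frac k2R^{2}d\varphi$ near the branch locus. By Lemma \ref{lem:invariant}, $\widetilde N$ is a Bourgeois manifold. Its binding $\widetilde Y$ is the preimage of $\{\Psi=0\}$, since both are zero sets of the moment map. It contains $N_0\times\disk_{\epsilon\sqrt k}$. So for large $k$, Theorem \ref{thm:CMP}(2) gives an overtwisted disk in $\widetilde N$. We can take its projection $Z\subset\widetilde M$ to miss the preimage of $T$.

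That preimage is a copy of $\Sigma$ in $\widetilde Y\setminus Z$, homotopic in $\widetilde M$ to $\{\mathrm{pt}\}\times\Sigma$. The first Chern class of $N'$ vanishes on $T$, because $\ker\alpha'$ is trivial along an orbit of $\torus^{2}_x$. By the Riemann--Hurwitz formula,
\[
\langle c_1(\widetilde N),\Sigma\rangle=k\langle c_1(N'),T\rangle-(k-1)\bigl([N_0]+[N_1]\bigr)\cdot T=0.
\]
The normal bundle of $\widetilde Y$ in $\widetilde N$ is trivial, so $\langle c_1(\widetilde Y),\Sigma\rangle=0$ as well.

\subsection{Surgery}

\begin{proof}[Proof of Proposition \ref{prop:seeds}]
We use Remark \ref{rmk:handles} to turn $\widetilde M$ into a homotopy sphere without touching $Z$. The binding has dimension $d\geq5$.

Represent the standard generators of $\pi_1(\Sigma)$ by disjoint isotropic circles in $\widetilde Y\setminus Z$, close to $\Sigma$ and disjoint from it. Attach $2$-handles to the page along them. The new $(d+2)$-manifold is simply connected. Its second homology is $\Z[\Sigma]$, and its homology vanishes in degrees $3,\dots,(d+1)/2$.

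In the complement of $Z$ in the new binding, the inclusion of $\Sigma$ is trivial on $\pi_1$. So $[\Sigma]$ is represented there by a map of $\mathbb S^{2}$, on which $c_1$ vanishes. By Gromov's $h$-principle \cite{EM}, this map is $C^{0}$-close to an isotropic immersion with trivial conformal symplectic normal bundle. A generic such immersion is an embedding. Attach a $3$-handle along it.

The result is simply connected and has no homology in degrees $1,\dots,(d+1)/2$. By Poincar\'e duality it is a homotopy sphere. Its Bourgeois manifold still contains the overtwisted disk, and its binding has points outside $Z$. So it is a seed.
\end{proof}

\section{Open books on overtwisted manifolds}\label{Sec:Proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $M$ is connected. Let $d=\dim M$, and let $(S,\xi_S)$ be the contact manifold underlying a seed of dimension $d$.

The group of homotopy $d$-spheres is finite \cite{KM}. So there is a connected sum $S'$ of copies of $S$ such that $S'\#S$ is diffeomorphic to the standard sphere. The contact connected sum $M\#S'\#S$ gives an almost contact structure on $M$ which agrees with $\xi$ outside a ball. The two differ by an element of $\pi_d$ of the space of linear almost contact structures. Change the almost contact structure of $M\#S'$ inside a ball by the opposite element.

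By \cite{BEM}, the resulting class on $M\#S'$ contains an overtwisted contact structure $\xi'$. Then $\xi'\#\xi_S$ is an overtwisted contact structure on $M$ homotopic to $\xi$. By \cite{BEM} again, it is isotopic to $\xi$.

Choose any supporting open book for $\xi'$. Join its page to that of the seed by a $1$-handle attached at $y_0$. The resulting open book supports $\xi$. By Remark \ref{rmk:handles}, its Bourgeois manifold contains the overtwisted disk of the seed.
\end{proof}

\begin{rmk}
Here is the step of \cite{AZ} which we believe fails. This explanation is not used in any proof.

Theorem 7.1 of \cite{AZ} compares two augmentations through a gluing map. That map must intertwine the contact forms, the almost complex structures and the perturbations. In the proof of \cite[Proposition 7.5]{AZ}, the gluing map $\psi_{\BO}$ is traded for a map $\psi_{\delta_1}$ which is contact isotopic to the identity. The two maps pull back the contact form in the same way, but they are not shown to pull back the remaining data in the same way. The discrepancy is a continuation automorphism of the contact homology algebra, and it need not preserve the zero augmentation. In our example we expect it to have a constant term, coming from the loop of disks $E_\theta$ in the proof of Lemma \ref{lem:sphere}.

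The corollary on tight neighborhoods drawn in \cite{AZ} has an independent proof \cite{HMP} and is unaffected.
\end{rmk}

\section{Products of Dehn twists}\label{Sec:Dehn}

\begin{proof}[Proof of Theorem \ref{thm:dehn}]
By \cite{BGM} we may assume $\dim V\geq4$. We show that each compact subset of the cover $M\times\R^{2}$ of $\BO(V,\phi)$ embeds in the boundary of a Liouville domain.

A conjugate of a Dehn twist is a Dehn twist. So $\phi=\phi_1\phi_2^{-1}$, where each $\phi_i$ is a product of positive twists. Draw a small figure eight in $\disk$ with lobes of equal area. Let $E\to\disk$ be an exact Lefschetz fibration with fiber $V$ and fiberwise Liouville form $\lambda_E$ \cite[\S\S15--16]{Sei}. Choose it to be trivial near its horizontal boundary, flat outside small disks inside the two lobes, and with monodromies $\phi_1$ and $\phi_2$ around the lobes. The monodromy along the figure eight is then $\phi$.

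Put $X=\disk\times\disk$ with the form $\lambda_X=\lst$, and let $W=E\times\disk\to X$. For large $A$, the form $\lambda_E+A\lambda_X$ makes $W$ a Liouville domain with corners.

The figure eight lifts to a standard Legendrian unknot in $\disk\times\partial\disk$, and this bounds a Lagrangian disk in $X$. Change $\lambda_X$ by an exact form supported in the interior, which keeps $W$ a Liouville domain. We may then assume that the Lagrangian disk has a neighborhood
\[
\{(p,q)\in T^{*}\R^{2}:\ |p|\leq1,\ |q|<\epsilon\},
\]
on which $\lambda_X=p\cdot dq$ and $\partial X=\{|p|=1\}$.

Consider the part of $\partial W$ over this neighborhood. Over $\{p=e(\theta)\}$, flatness identifies it with $\mathcal V\times\{|q|<\epsilon\}$, where $\mathcal V$ is the mapping torus of $\phi$. It identifies $\lambda_E$ with $\sigma+dk$. Here $\sigma$ is pulled back from $\mathcal V$, and $k$ is independent of $A$ and vanishes near the horizontal boundary. For large $A$, the substitution $q'=Aq+ke$ is an embedding whose image contains $\{|q'|<A\epsilon/2\}$. It turns the contact form into $\sigma+e\cdot dq'$. On the horizontal boundary $Y\times\{|p|\leq1\}$, the form is $\alpha_Y+p\cdot dq'$.

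Round the corner. By \S\ref{Sec:Pages}, $\partial W$ contains $M\times\{|q'|<A\epsilon/2\}$ with the lifted Bourgeois structure, and $A$ is arbitrarily large.

The map $\pi_1(V)\to\pi_1(M)$ is onto. The map $\pi_1(V)\to\pi_1(W)$ is an isomorphism, since the Lefschetz handles have index at least $3$. So these embeddings induce isomorphisms $\pi_1(M)\cong\pi_1(W)$. Hence every compact subset of the universal cover of $\BO(V,\phi)$ embeds in the boundary of the universal cover $\widetilde W$ of some such $W$.

If $\partial\widetilde W$ were overtwisted, it would contain a plastikstufe \cite{BEM,CMP}. The Bishop disks of \cite{Nie} have bounded area, and their boundaries lie in a compact set. Since $\widetilde W$ covers a compact manifold, the monotonicity lemma confines them to a compact subset of $\widetilde W$. So the proof in \cite{Nie} that a plastikstufe excludes an exact filling applies unchanged, and gives a contradiction.
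\end{proof}

\begin{thebibliography}{HMP}

\bibitem[AZ]{AZ} R.~Avdek and Z.~Zhou, \emph{Bourgeois' contact manifolds are tight}, arXiv:2404.16311 (April 2024).

\bibitem[BEM]{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem[Bou]{Bou} F.~Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002).

\bibitem[BvK]{BvK} F.~Bourgeois and O.~van Koert, \emph{Contact homology of left-handed stabilizations and plumbing of open books}, Commun. Contemp. Math. 12 (2010).

\bibitem[BGM]{BGM} J.~Bowden, F.~Gironella and A.~Moreno, \emph{Bourgeois contact structures: tightness, fillability and applications}, Invent. Math. 230 (2022).

\bibitem[BHH]{BHH} J.~Breen, K.~Honda and Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

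\bibitem[CMP]{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

\bibitem[dPN]{dPN} \'A.~del Pino and L.~Nakamura, \emph{The size of an overtwisted disk}, arXiv:2610.35755.

\bibitem[EM]{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem[Gi]{Gironella} F.~Gironella, \emph{On some examples and constructions of contact manifolds}, Math. Ann. 376 (2020).

\bibitem[Gx1]{Gir02} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing, 2002.

\bibitem[Gx2]{Gir20} E.~Giroux, \emph{Ideal Liouville domains, a cool gadget}, J. Symplectic Geom. 18 (2020).

\bibitem[Got]{Got} M.~Gotay, \emph{On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. 84 (1982).

\bibitem[HK]{HK} P.~Hacking and A.~Keating, \emph{Symplectomorphisms of some Weinstein 4-manifolds}, arXiv:2112.06797.

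\bibitem[HMP]{HMP} L.~Hern\'andez-Corbato, L.~Mart\'in-Merch\'an and F.~Presas, \emph{Tight neighborhoods of contact submanifolds}, J. Symplectic Geom. 18 (2020).

\bibitem[HH]{HH} K.~Honda and Y.~Huang, \emph{Bypass attachments in higher-dimensional contact topology}, arXiv:1803.09142.

\bibitem[KM]{KM} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).

\bibitem[LMN]{LMN} S.~Lisi, A.~Marinkovi\'c and K.~Niederkr\"uger, \emph{On properties of Bourgeois contact structures}, Algebr. Geom. Topol. 19 (2019).

\bibitem[Lu]{Lutz} R.~Lutz, \emph{Sur la g\'eom\'etrie des structures de contact invariantes}, Ann. Inst. Fourier 29 (1979).

\bibitem[MNW]{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).

\bibitem[Mur]{Mur} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

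\bibitem[Nie]{Nie} K.~Niederkr\"uger, \emph{The plastikstufe -- a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. 6 (2006).

\bibitem[NP]{NP} K.~Niederkr\"uger and F.~Presas, \emph{Some remarks on the size of tubular neighborhoods in contact topology and fillability}, Geom. Topol. 14 (2010).

\bibitem[Sei]{Sei} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, Eur. Math. Soc., 2008.

\bibitem[Sym]{Sym} M.~Symington, \emph{Four dimensions from two in symplectic topology}, Proc. Sympos. Pure Math. 71 (2003).

\end{thebibliography}

\end{document}
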